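# Equivariant Seiberg–Witten Floer homology: coherent diffeomorphism invariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the full automorphism group of a spin$^c$ rational homology 3-sphere acts homotopy coherently on its equivariant Seiberg–Witten Floer spectrum. The main step is to show that the Dirac index of every bundle of rational homology 3-spheres vanishes integrally.

## Table of Contents

1. Introduction
2. Parametrized version of the equivariant theory
3. Invariance
4. Spectral sections
5. Splitting along spheres
6. Splitting along tori

## 1. Introduction

Let $Y$ be an oriented rational homology 3-sphere with a spin$^c$ structure $\mathfrak s$. R. Ye [29] defines equivariant Floer groups of $Y$ by coupling the Seiberg–Witten flow to $\mathbf S=S^{2n-1}$ or $S^\infty$. His main theorem says that they are diffeomorphism invariants up to a shift of degree; see also Marcolli–Wang [22].

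Much more is now known. Kronheimer and Mrowka [18] made monopole Floer homology functorial. Manolescu [20], [21] constructed an absolutely graded $S^1$-spectrum $SWF(Y,\mathfrak s)$, which is a $\mathrm{Pin}(2)$-spectrum when $\mathfrak s$ is spin. Lidman and Manolescu [19] identified its equivariant homology with monopole Floer homology. These results compare two metrics, or treat one diffeomorphism, at a time. Here we prove invariance under the whole topological group of automorphisms, with all higher homotopies, at the level of spectra.

**Coherent Invariance**

Let $\mathcal G$ be the group of orientation preserving diffeomorphisms of $Y$ equipped with a lift to $\mathfrak s$. Our main result is Theorem 3.1. It says the following.

*For every $(Y,\mathfrak s)$, the Seiberg–Witten flow defines a family of genuine $S^1$-spectra over $B\mathcal G$ whose fibre is a specified suspension of $SWF(Y,\mathfrak s)$. The family is unique up to suspension by a virtual complex bundle. On compact subgroups it recovers the action on the Conley index. For spin structures the same holds $\mathrm{Pin}(2)$-equivariantly.*

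We obtain absolutely graded Floer groups, for each $\mathbf S$, of every bundle with fibre $(Y,\mathfrak s)$ and of every homotopy coherent group action. Invariance in the sense of [29] corresponds to a base consisting of one point.

The closest earlier results are those of Baraglia–Hekmati [1] and Montague [24], who treat finite groups. They need an invariant metric, and so does the boundary action in the work of Kang–Park–Taniguchi [16] on coherent actions on 4-manifolds. Sasahira–Stoffregen [26], developing ideas of [17], construct a spectrum over the Picard torus of a fixed manifold, assuming that a spectral section exists. F. Ye [28] has treated higher coherence for instanton chain complexes, and records the monopole analogue as an expectation.

We work throughout in Manolescu's model. We do not compare it with the chain complexes of [29], and we do not construct cobordism maps.

**Spectral Sections**

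A family of Dirac operators over $B$ has an index in $K^1(B)$. It obstructs a continuous splitting of the spinors into positive and negative halves, that is, a spectral section in the sense of Melrose–Piazza [23]. Without one, only a twisted spectrum in the sense of Douglas can be expected (see [14]). A twisted Seiberg–Witten theory has been announced by Behrens, Hedenlund and Kragh.

We show that *every spin$^c$ bundle of rational homology spheres has a spectral section* (Theorem 4.1). This includes the universal bundle, whose base is not compact. The statement fails for every fibre with $b_1>0$ (Remark 4.5).

Ebert [9] proved that the index of the odd signature operator always vanishes. For spin bundles of 3-manifolds this implies that the Chern character of the Dirac index vanishes. His argument uses the constant rank of the kernel, which the Dirac operator lacks.

**Splitting Along Spheres and Tori**

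We prove instead that every such bundle is fibrewise spin$^c$ cobordant to a bundle with compact structure group (Theorem 4.2). The proof uses geometrization and the known homotopy types of diffeomorphism groups.

For spheres we rely on the space of separating systems of Boyd–Bregman–Steinebrunner [5]. Cutting and capping in families is the idea behind their splitting map [6], which goes back to Hatcher. What we add is an explicit bundle of cobordisms. For tori we perform Dehn fillings in families. There is one configuration in which the spin$^c$ structure would not extend over the fillings, and we exclude it by a signature congruence.

## 2. Parametrized version of the equivariant theory

A *base* $B$ is a connected, countable, locally finite simplicial complex. Since $\mathcal G$ has countable homotopy groups, $B\mathcal G$ is weakly equivalent to a base.

A *family* $E\to B$ is an oriented $Y$-bundle with a spin$^c$ structure on its vertical tangent bundle which restricts to $\mathfrak s$. Equivalently, it is a bundle with structure group $\mathcal G$. All objects are smooth along the fibres and continuous in $b\in B$ for the $C^\infty$ topology. Put $\Gamma=S^1$.

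In the *spin case*, the vertical tangent bundle is spin, $\mathcal G$ consists of spin automorphisms, and $\Gamma=\mathrm{Pin}(2)$. All projections and bundles of spinors are then required to be quaternionic.

Choose fibre metrics and fibrewise spin$^c$ connections with flat determinant. Both choices range over convex sets. We get Dirac operators $D_b$ on the spaces $H_b$ of $L^2$ spinors.

A local trivialization of $E$ identifies the $H_b$ unitarily with a fixed $L^2$ space. We call a family of bounded operators *continuous* if it is norm continuous in these trivializations. For compact operators it suffices to check one trivialization, since the transition maps are strongly continuous.

Fix smooth functions $\chi,\rho:\mathbb R\to[0,1]$. We require $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[1,\infty)$, and that $\rho$ is supported in $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$. The families $\chi(D)$ and $\rho(D)$ are continuous.

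**Definition 2.1.** A *spectral section* is a continuous family of orthogonal projections $Q_b$ of $H_b$ with the following property. For some continuous $r:B\to(0,\infty)$, $Q_b$ is $1$ on eigenvectors of $D_b$ with eigenvalue $>r(b)$, and $0$ on those with eigenvalue $<-r(b)$.

In this section we assume that a spectral section $Q$ is given.

**Finite Dimensional Approximation**

Let $V_b=i\ker d^*\oplus H_b$ be the Coulomb slice, and let $l=*d\oplus D_b$. Write $V_b^\mu$ for the span of the eigenvectors of $l$ with eigenvalue in $[-\mu,\mu]$. Let $\hat Q$ be the sum of $Q$ and the positive spectral projection of $*d$. We use the Sobolev norm $\|x\|_6=\|(1+l^2)^3x\|_{L^2}$.

The Seiberg–Witten trajectory equation is
$$\dot x=-lx-c(x).\tag{2.1}$$
Here $c$ is a $\Gamma$-equivariant polynomial map of the $L^2_6$ completion of $V_b$. It is jointly continuous in $(b,x)$, and bounded on bounded sets locally uniformly in $b$.

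We use Manolescu's compactness theorem [20, Proposition 1]: there is $R$ such that every $L^2_6$-bounded solution of (2.1) on $\mathbb R$ satisfies $\|x(t)\|_6<R$ for all $t$. The constant depends only on bounds for the geometry and on elliptic constants, which are locally uniform in $b$. We may therefore take $R=R(b)$ continuous.

The next lemma adapts [20, Proposition 3] to families.

**Lemma 2.2.** *There is a continuous function $\Lambda>r$ on $B$ with the following property. Let $p=f(l_b)$ and $q=g(l_b)$, where $f,g:\mathbb R\to[0,1]$ have bounded support and equal $1$ on $[-\Lambda(b)/2,\Lambda(b)/2]$. If $x:\mathbb R\to V_b^\mu$, for some $\mu$, satisfies*
$$\dot x=-lx-p\,c(qx),\qquad \sup_t\|x(t)\|_6\le 2R(b),$$
*then $\|x(t)\|_6<R(b)$ for all $t$.*

*Proof.* It suffices to find a constant $\Lambda$ over each compact subset of $B$. There we have $\|p\,c(qx)\|_6\le C$. Apply variation of constants, integrating from $-\infty$ on the positive eigenspaces and from $+\infty$ on the negative ones. This shows that the component of $x(t)$ orthogonal to $V_b^\nu$ has norm at most $2C/\nu$. Hence, in a local trivialization, the values of all such solutions form a precompact subset of $L^2_6$. Their time derivatives are bounded in $L^2_5$.

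If no constant works, there are $b_n\to b$, $\Lambda_n\to\infty$ and solutions with $\|x_n(0)\|_6\ge R(b_n)$. By Arzelà–Ascoli a subsequence converges in $L^2_6$, locally uniformly in $t$. The operators $p_n,q_n$ have norm at most $1$ and converge strongly to the identity. So the limit is a bounded solution of (2.1) with $\|x(0)\|_6\ge R(b)$, a contradiction. $\square$

Any larger $\Lambda$ has the same property. Put $p=\rho(l/\Lambda)$. Let $\bar l$ be obtained from $l$ by replacing the eigenvalues above $\Lambda$ by $\Lambda$, and those below $-\Lambda$ by $-\Lambda$. Choose a compactly supported smooth function $u$ equal to $1$ on $[0,2]$, and consider
$$\dot x=-\bar l x-u(\|px\|_6/R)\,p\,c(px).\tag{2.2}$$
Note that $\hat Q$ preserves $V^\Lambda$, and that
$$\bar l=\Lambda(2\hat Q-1),\quad p=0\qquad\text{on }(V^\Lambda)^\perp.\tag{2.3}$$

Let $K\subset B$ be a finite subcomplex. A $\Gamma$-invariant subbundle $F\subset V|_K$ is *admissible* if $\bar lF\subset F$ and $V_b^{\Lambda(b)}\subset F_b\subset V_b^\mu$ for some constant $\mu$. By (2.3), the condition $\bar lF\subset F$ may be replaced by $\hat QF\subset F$. We put $F^-=F\cap\ker\hat Q$.

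**Lemma 2.3.** *For all $K$ and $\nu$ there is an admissible bundle over $K$ containing every $V_b^\nu$.*

*Proof.* This is the usual stabilization argument; compare [2]. Assume $\nu\ge\max_K\Lambda$. Then $\Theta=\rho(l/2\nu)$ is a continuous family of finite rank operators commuting with $\hat Q$.

The form and spinor parts of $\operatorname{im}\hat Q$ and $\ker\hat Q$ are Hilbert bundles of infinite rank, hence trivial [7]. So there is a finite rank subbundle $G$, invariant under $\Gamma$ and $\hat Q$, whose orthogonal projection $\pi$ satisfies $\|(1-\pi)\Theta\|<1$. Replacing $G$ by $\rho(l/\mu)G$ for large $\mu>2\nu$, we may assume $G\subset V^\mu$. Now
$$F=\{x:(1-\Theta)x\in G\}=\bigl(1-(1-\pi)\Theta\bigr)^{-1}G$$
is a subbundle. It is invariant under $\Gamma$ and $\hat Q$, and $V^\nu\subset F\subset V^\mu$. $\square$

Equation (2.2) defines a complete fibre preserving flow on any admissible $F$. By (2.3) its bounded trajectories lie in $V^\Lambda$, where $\bar l=l$. By Lemma 2.2, the disc bundle $\{\|x\|_6\le2R\}$ is an isolating neighbourhood.

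**The Parametrized Spectrum**

We use the following facts about the equivariant Conley index [25], [10].

- Invariant index pairs exist. The quotients of any two are related by flow-defined homotopy equivalences, which are transitive up to flow-defined homotopies.
- Consider a one-parameter family of flows with a common isolating neighbourhood. The index at a parameter value includes by a homotopy equivalence into the index of the total flow over any sufficiently short interval containing that value.

Choose an index pair $(N_1,N_0)$ for the flow on the total space of $F$. For a closed simplex or a point $\sigma$ of $K$, put
$$I_F(\sigma)=N_1|_\sigma\,/\,N_0|_\sigma .$$

For $b\in\sigma$, the inclusion $I_F(b)\to I_F(\sigma)$ is a $\Gamma$-homotopy equivalence. Indeed, trivialize $F$ and its disc bundle over $\sigma$, and pull the flow back along a contraction of $\sigma$ to $b$. By the two facts above, the truth of the assertion is locally constant along the contraction. At the end the flow is a product, and the map is $I_F(b)\to\sigma_+\wedge I_F(b)$.

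Thus $I_F$ is a functor on the face poset of $K$ taking all arrows to equivalences. It therefore defines a functor on the $\infty$-groupoid $K$. Let $\mathrm{Sp}^\Gamma$ be the $\infty$-category of genuine $\Gamma$-spectra, and set
$$X_F=S^{-F^-}\wedge\Sigma^\infty I_F\in\operatorname{Fun}(K,\mathrm{Sp}^\Gamma).$$

Suppose $F\subset F'$ are admissible. By (2.3), $F'=F\oplus G^+\oplus G^-$ with $F'^-=F^-\oplus G^-$. The flow on $F'$ is exactly the fibre product of the flow on $F$ with the linear flows $\dot x=\mp\Lambda x$ on $G^\pm$. Product index pairs give $I_{F'}\simeq S^{G^-}\wedge I_F$, and hence
$$X_{F'}\simeq X_F.\tag{2.4}$$
Flow-defined maps and homotopies preserve fibres, so they are natural in $\sigma$. Consequently the equivalences (2.4) are independent of the index pairs and transitive, up to homotopy in $\operatorname{Fun}(K,\mathrm{Sp}^\Gamma)$.

Exhaust $B$ by finite subcomplexes $K_1\subset K_2\subset\cdots$. By Lemma 2.3 there are admissible $F_j$ over $K_j$ with $F_j\subset F_{j+1}|_{K_j}$. We have
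$$\operatorname{Fun}(B,\mathrm{Sp}^\Gamma)=\lim_j\operatorname{Fun}(K_j,\mathrm{Sp}^\Gamma).$$
An object of this sequential limit is a sequence of objects with equivalences between consecutive ones. Up to equivalence, it depends only on the homotopy classes of those equivalences.

**Definition 2.4.** $X(E,Q):B\to\mathrm{Sp}^\Gamma$ is the functor given by the $X_{F_j}$ and (2.4).

**Lemma 2.5.** *Up to equivalence, $X(E,Q)$ depends only on $E$, its metrics and connections, and $Q$. For a map of bases $f$ we have $X(f^*E,f^*Q)\simeq f^*X(E,Q)$.*

*Proof.* First fix $R$ and $\Lambda$. By Lemma 2.3, any two sequences $(K_j,F_j)$ are contained termwise in a third. Transitivity of (2.4) gives independence of the sequence.

If $f$ maps each simplex into a simplex, pull back all the data, including the index pairs. The induced maps of indices are equivalences, as one sees by comparing with the index over a point. This proves the pullback formula for such $f$, and in particular for subdivisions.

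It follows that data over $B\times[0,1]$ give equivalent functors at the two ends. Two choices of $(R,\Lambda)$ are joined by first enlarging $\Lambda$ and then interpolating $R$. Finally, a general $f$ is homotopic to a simplicial map. $\square$

## 3. Invariance

We now prove the main result, granting Theorem 4.1.

**Theorem 3.1.** *Let $E\to B$ be any family whose fibre is a rational homology sphere $(Y,\mathfrak s)$.*

*(1) For any metrics and connections there is a spectral section $Q$, and hence a functor $X(E,Q):B\to\mathrm{Sp}^\Gamma$, compatible with pullback. There is a rational number $m$, given by (3.1) below, such that each value of this functor is $\Sigma^{m\mathbb C}SWF(Y,\mathfrak s)$.*

*(2) Any other choice of metrics, connections and spectral section gives $S^\xi\wedge X(E,Q)$, for a virtual complex bundle $\xi:B\to\mathbb Z\times BU$ whose rank is the change in $m$.*

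*(3) Suppose $E$ is associated with a principal bundle for a compact Lie group $G\to\mathcal G$. Then the choices can be made so that $X(E,Q)$ is the associated bundle of Manolescu's desuspended Conley indices for a $G$-invariant metric.*

*In particular, the universal family gives a homotopy coherent action of $\mathcal G$ on $\Sigma^{m\mathbb C}SWF(Y,\mathfrak s)$ which extends, up to the twists in (2), the geometric actions of all compact subgroups. In the spin case $\xi$ is quaternionic and $m\mathbb C$ means $\frac m2\mathbb H$.*

*Proof.* (1) The existence of $Q$ is Theorem 4.1, and compatibility with pullback is Lemma 2.5.

Over a point $b$ take $F=V_b^\mu$ with $\mu$ large. Deform $\bar l$ linearly to $l$; this does not change the bounded trajectories. Then deform the two factors $p$ in $p\,c(px)$ linearly to Manolescu's projection and to the identity. By Lemma 2.2 the ball remains isolating. So $I_F(b)$ is the Conley index $I^\mu$ of [20], [21].

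By definition,
$$SWF(Y,\mathfrak s)=\Sigma^{-n(Y,\mathfrak s,g_b)\mathbb C}\,\Sigma^{-V^\mu_{\le0}}I^\mu ,$$
where $V^\mu_{\le0}$ is the nonpositive part of $V_b^\mu$ and $n\in\mathbb Q$ is Manolescu's correction term. The assertion therefore holds with
$$m=n(Y,\mathfrak s,g_b)+\dim_{\mathbb C}(V^\mu_{\le0}\cap H_b)-\dim_{\mathbb C}(V_b^\mu\cap\ker Q_b).\tag{3.1}$$
This is independent of large $\mu$. Where $\pm\mu$ are not eigenvalues, the last term is locally constant in $b$. So is the sum of the first two, by the spectral flow formula for $n$ in [20]. Hence $m$ is constant.

(2) Let $Q,Q'$ be spectral sections for the same metrics and connections, and take $\Lambda$ large for both. The flow (2.2) and the notion of admissibility do not involve the spectral section. Thus
$$X_{F_j}(Q')\simeq S^{\xi_j}\wedge X_{F_j}(Q),\qquad \xi_j=F_j^-(Q)-F_j^-(Q').$$
The form parts cancel, so $\xi_j$ is complex. Passing from $F_j$ to $F_{j+1}$ adds the same bundle $G^-$ to both terms. Hence the $\xi_j$ assemble into a virtual bundle $\xi$, compatibly with (2.4). Its rank is the change in (3.1).

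Given two choices of metrics and connections, join them over $B\times[0,1]$. By Theorem 4.1 this family has a spectral section. Apply the preceding comparison at each end.

(3) Average the metric and the connection. Let $Q$ be the positive spectral projection, and take $R$ and $\Lambda$ constant. Let $F$ and its index pair be associated with $V^\mu$ and a $G\times\Gamma$-invariant index pair in $V^\mu$. The deformation in (1) is $G$-equivariant, which gives the claim. $\square$

**Definition 3.2.** For $\mathbf S=S^{2n-1}$ or $S^\infty$ and any coefficient group, put
$$FH_*(E;\mathbf S)=H_{*+2m}\Bigl(\operatorname*{colim}_B\,(\mathbf S_+\wedge X(E,Q))_{hS^1}\Bigr).$$
Define $FH^*(E;\mathbf S)$ in the same way.

**Corollary 3.3.** *These absolutely graded groups depend, up to isomorphism, only on the family $E$. There is a spectral sequence*
$$E^2_{pq}=H_p\bigl(B;FH_q(Y;\mathbf S)\bigr)\Longrightarrow FH_{p+q}(E;\mathbf S),$$
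*with local coefficients.*

*Proof.* With its scalar circle action, $\xi$ is a virtual complex bundle over $B\times BS^1$. It is therefore oriented, and $H\mathbb Z\wedge S^\xi$ is the constant family $\Sigma^{2\operatorname{rk}\xi}H\mathbb Z$. Now use Theorem 3.1(2). The spectral sequence comes from the skeleta of $B$. $\square$

For $\mathbf S=S^\infty$ and integer coefficients, the stalk is $\widecheck{HM}_*(Y,\mathfrak s)$ by [19].

**Remark 3.4.** A homotopy coherent action of a group $G$ on $Y$ preserving the class of $\mathfrak s$ is a map $BG\to B\mathrm{Diff}^+(Y,[\mathfrak s])$. Pull back $B\mathcal G$ and the universal spectrum along it, and apply Definition 3.2 with $\mathbf S=S^1$. For a genuine action of a finite group, the result is the cohomology of [1], by Theorem 3.1(3). So that theory extends to coherent actions of arbitrary groups, and depends only on the homotopy class of the classifying map.

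## 4. Spectral sections

**Theorem 4.1.** *Every family of rational homology spheres, with any metrics and connections, has a spectral section. In the spin case it has a quaternionic one.*

Call a closed 3-manifold $P$ *rigid* if it has a metric for which $\mathrm{Isom}(P)\to\mathrm{Diff}(P)$ is a weak equivalence. We deduce Theorem 4.1 from the following result, which is proved in Sections 5 and 6.

**Theorem 4.2.** *For every family $E\to B$ there is a spin$^c$ bundle $W\to B$ of compact connected 4-manifolds with $\partial W=E\sqcup-E'$, such that every component of a fibre of $E'$ is a rigid rational homology sphere. In the spin case $W$ is spin.*

**Lemma 4.3.** *The bundle $E'$ has metrics and connections for which the spectrum of the Dirac operator $D'_b$ is independent of $b$.*

*Proof.* By rigidity the structure group reduces to isometries. Then the Riemannian spin$^c$ fibres are locally isomorphic to one another. Since $b_1=0$, connections with flat determinant are unique up to gauge. $\square$

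Write $\equiv$ for equality modulo compact operators.

**Lemma 4.4.** *Let $P$ be a continuous family of orthogonal projections. Let $A$ be a continuous family of operators, injective on $\operatorname{im}P$, with $AP\equiv P$. Then $A(\operatorname{im}P)$ is closed, and the projection onto it is continuous and $\equiv P$.*

*Proof.* The operator $PA^*AP+1-P$ is injective and $\equiv1$, hence invertible. The projection is $AP(PA^*AP+1-P)^{-1}PA^*$. $\square$

*Proof of Theorem 4.1.* Extend the given data on $E$, and those of Lemma 4.3 on $E'$, over $W$, as products near the boundary. Let $H'_b$ be the space of $L^2$ spinors on $E'_b$.

As in [23] we use the Calderón projection. The facts needed are these ([4, Chapters 8, 9, 12], [3]).

- The spaces of boundary values of positive and of negative harmonic spinors on $W_b$ are orthogonal complements in $H_b\oplus H'_b$. Here the two spinor bundles are identified by Clifford multiplication by the normal.
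- The orthogonal projections onto these spaces are continuous in $b$.
- One of the two projections, say $C$, satisfies $C\equiv\chi(D)\oplus\chi(-D')$.

Since $W_b$ is connected, unique continuation shows that a harmonic spinor vanishing on $E_b$ is zero. Thus
$$\operatorname{im}C\cap H'=0=\ker C\cap H'.\tag{4.1}$$

Choose a real number $a$ outside the common spectrum of the $-D'_b$. Let $P'$ be the spectral projection of $-D'$ for $(a,\infty)$, extended by zero on $H$. It is continuous, and $CP'\equiv P'$. By (4.1) and Lemma 4.4, the projection $C_1$ onto $C(\operatorname{im}P')$ is continuous and $\equiv P'$.

Hence $C_2=C-C_1$ is a continuous projection with $C_2\equiv\chi(D)\oplus0$. By (4.1), the projection $H\oplus H'\to H$ is injective on $\operatorname{im}C_2$. A second application of Lemma 4.4 gives a continuous projection $Q_0$ of $H$ with $Q_0\equiv\chi(D)$.

Now $Z=Q_0-\chi(D)$ is a continuous family of compact operators. Put $Z_r=\rho(D/r)Z\rho(D/r)$. Then $Z_r\to Z$ in norm as $r\to\infty$, locally uniformly on $B$. Choose a continuous $r\ge1$ with $\|Z-Z_r\|<\frac12$. The self-adjoint operator $\chi(D)+Z_r$ does not have $\frac12$ in its spectrum, and its spectral projection for $(\frac12,\infty)$ is a spectral section.

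In the spin case every operator used commutes with the quaternionic structure. $\square$

**Remark 4.5.** Suppose $b_1(Y)>0$. Choose $\mathfrak s$ and $v:Y\to S^1$ with $d=\langle c_1(\mathfrak s)\cup[v],[Y]\rangle\ne0$. Gluing by the gauge transformation $v$ gives a family over the circle with spectral flow $\pm d/2$, so it has no spectral section. Thus a closed connected oriented 3-manifold is a rational homology sphere if and only if all spin$^c$ bundles with that fibre have spectral sections.

## 5. Splitting along spheres

In the last two sections, *cobordant* means fibrewise cobordant through a spin$^c$ bundle with connected fibres, or a spin bundle in the spin case.

**Proposition 5.1.** *Let $Y=P_1\#\cdots\#P_n$, $n\ge2$, be the prime decomposition. Every family with fibre $Y$ is cobordant to a bundle with fibre $P_1\sqcup\dots\sqcup P_n$.*

All spheres in $Y$ separate, and the $P_i$ are irreducible. A *separating system* is a union of disjoint, essential, pairwise nonparallel spheres which cuts $Y$ into punctured copies of the $P_i$ and punctured 3-spheres. The number of spheres is bounded, say by $N$. These systems form a topological poset under inclusion. By [5, Section 3], its nerve has contractible realization.

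**Lemma 5.2.** *After subdivision, $B$ is a union of subcomplexes $K_1,\dots,K_N$ carrying subbundles $A_k\subset E|_{K_k}$ of compact 3-manifolds such that, in each fibre:*

*(1) the components of $A_k$ are punctured 3-spheres;*

*(2) the closure $C_k$ of the complement of $A_k$ consists of one punctured copy of each $P_i$;*

*(3) $A_k\subset\operatorname{int}A_{k'}$ over $K_k\cap K_{k'}$ whenever $k<k'$.*

*Proof.* The bundle of realized nerves has a section. Let $O_k\subset B$ be the open set on which a system with exactly $k$ spheres has positive barycentric coordinate. This system $\Sigma_k$ varies continuously over $O_k$, and $\Sigma_k\subset\Sigma_{k'}$ on overlaps for $k<k'$.

Subdivide so that $B$ is covered by subcomplexes $K_k\subset O_k$. Choose a sufficiently small continuous function $\epsilon>0$ on $B$. Let $A_k$ be the union of the closed $k\epsilon$-neighbourhood of $\Sigma_k$ and the punctured 3-spheres cut out by $\Sigma_k$. $\square$

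Let $A$ be a punctured 3-sphere, and let $\Sigma\supset\partial A$ be a finite union of disjoint spheres in $A$. A *round structure* on $(A,\Sigma)$ is an orientation preserving embedding $A\to S^3$ taking each component of $\Sigma$ to a round sphere, modulo Möbius transformations.

**Lemma 5.3.** *The space of round structures is weakly contractible.*

*Proof.* We use Hatcher's theorem [12]: $\mathrm{Diff}_\partial(D^3)$ is contractible and $\mathrm{Diff}^+(S^3)\simeq SO(4)$. It implies that the space of ordered systems of disjoint smooth closed balls, in an open round ball or in $S^3$, is weakly equivalent to its subspace of round systems. Indeed, both are equivalent to the configuration space of points.

Regard $A$ as a subset of $S^3$. Let $\mathcal D(\Sigma)\subset\mathrm{Diff}^+(S^3)$ consist of the diffeomorphisms making $\Sigma$ round. Restriction to $A$ is a fibration, with contractible fibres, onto the space of embeddings in question. The Möbius group acts principally on that space and is equivalent to $SO(4)$. So it suffices to show that $\mathcal D(\Sigma)\to\mathrm{Diff}^+(S^3)$ is a weak equivalence.

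Suppose $\Sigma$ has at least two components. Then some component bounds a ball $\beta$ whose interior contains components $S_1,\dots,S_t$, $t\ge1$, bounding disjoint balls in $\beta$, and no others. Remove the $S_i$ to get $\Sigma'$.

Both $\mathcal D(\Sigma)$ and $\mathcal D(\Sigma')$ fibre over the space of round balls by $f\mapsto f(\beta)$. On a fibre of $\mathcal D(\Sigma')$, the map $f\mapsto(f(S_i))_i$ is a fibration over the ball systems in $f(\beta)$, by isotopy extension. The corresponding fibre of $\mathcal D(\Sigma)$ is the preimage of the round systems. Hence $\mathcal D(\Sigma)\to\mathcal D(\Sigma')$ is a weak equivalence.

By induction we reach a single sphere. It is handled in the same way, using one ball in $S^3$. $\square$

For nonempty $J\subset\{1,\dots,N\}$ put $K_J=\bigcap_{k\in J}K_k$.

**Lemma 5.4.** *Let $\mathcal M_J\to K_J$ be bundles with weakly contractible fibres, with transitive restriction maps $\mathcal M_{J'}\to\mathcal M_J|_{K_{J'}}$ for $J\subset J'$. Then they have compatible sections.*

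*Proof.* Use descending induction on $|J|$. The section of $\mathcal M_J$ is prescribed on the subcomplex $\bigcup_{J'\supsetneq J}K_{J'}$. The prescriptions agree because $K_{J'}\cap K_{J''}=K_{J'\cup J''}$. The section extends because the fibre is weakly contractible. $\square$

*Proof of Proposition 5.1.*

**Step 1. Capping.** Apply Lemma 5.4 to the round structures on the components of $A_{\max J}$, with $\Sigma=\bigcup_{k\in J}\partial A_k$. We obtain round structures on all the $A_k$, compatible with the inclusions.

Let $S$ be a boundary sphere of a component $A$ of $A_k$. Let $\beta_S$ be a copy of the round ball bounded by $S$ which contains $A$. Define
$$E'_k=C_k\cup\coprod_{S\subset\partial A_k}\beta_S .$$
Near $S$ this space is identified with a neighbourhood of $S$ in $Y$, which gives it a smooth structure. Its fibre is $\bigsqcup P_i$.

Let $k<k'$. Each component of $C_k$ contains exactly one component of $C_{k'}$, and spheres separate. So $C_k$ is the union of $C_{k'}$ and disjoint punctured 3-spheres $R_S\subset A_{k'}$, one for each sphere $S\subset\partial A_{k'}$. The other boundary spheres $S'$ of $R_S$ lie in $\partial A_k$, and
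$$\beta_S=R_S\cup\coprod_{S'}\beta_{S'}.\tag{5.1}$$
This identifies $E'_k$ with $E'_{k'}$. On a triple overlap all the identifications come from the round structure with the largest index, so they form a cocycle. We obtain a bundle $E'\to B$.

**Step 2. Half-balls.** Regard $S^3$ as the boundary of the Poincaré ball $D^4$. Let $\Delta_S\subset D^4$ be the closure of the hyperbolic half-space with ideal boundary $\beta_S$. It is diffeomorphic to the half-ball $\{|x|^2+t^2\le1,\ t\ge0\}$, with $\beta_S=\{t=0\}$. Call its other face the *wall*.

Consider the embeddings
$$e=(e_1,e_2):\coprod_{S\subset\partial A_k}\Delta_S\to E'_b\times[0,\infty)$$
which restrict to the inclusions $\beta_S\subset E'_b\times0$ and have $e_2>0$ elsewhere. They form a contractible space. Indeed, as $s\to0$ the embeddings $(e_1(x,st),e_2(x,st)/s)$ deform this space to the convex set of maps $(x,h(x)t)$ with $h>0$.

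By (5.1), an embedding for $k'$ restricts to one for $k<k'$. By Lemma 5.4 we may choose the embeddings compatibly. Choose a continuous function $L>0$ on $B$ so that their images lie below height $L$.

**Step 3. The cobordism.** For a region $A\subset S^3$ bounded by disjoint round spheres, let $\hat A\subset D^4$ be the region bounded by $A$ and the corresponding walls.

Over $K_k$, cut all the $e(\Delta_S)$ out of $E'\times[0,L]$, keeping their walls. Then glue in $\hat A$ along its walls, once for each component $A$ of $A_k$. Near the wall of $S$, the regions $\hat A$ and $\Delta_S$ coincide. So the result $W_k$ is a smooth bundle. Its boundary consists of $E'\times L$ and $C_k\cup A_k=E$.

For $k<k'$ we have $\Delta_S=\hat R_S\cup\coprod\Delta_{S'}$. Also, $\hat A_{k'}$ is the union of $\hat A_k$ and the $\hat R_S$. Thus $W_k$ and $W_{k'}$ consist of the same pieces with the same gluings: each $\hat R_S$ is counted in $E'\times[0,L]$ for $W_k$, and in $\hat A_{k'}$ for $W_{k'}$. These identifications again form a cocycle, and we obtain a bundle $W\to B$.

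**Step 4. The spin$^c$ structure.** The fibre $W_b$ is the boundary connected sum of the $P_i\times[0,1]$. It is obtained from $Y\times[0,1]$ by attaching 3-handles. The structure $\mathfrak s$ extends over them, since $c_1(\mathfrak s)$ vanishes on spheres.

The space of extensions has homotopy groups $H^{2-i}(W_b,Y;\mathbb Z)$, or $H^{1-i}(W_b,Y;\mathbb Z/2)$ in the spin case. These vanish for all $i\ge0$. So the bundle of extensions has a section over $B$. $\square$

## 6. Splitting along tori

**Proposition 6.1.** *If $Y$ is irreducible, every family with fibre $Y$ is cobordant to a bundle whose fibre is a disjoint union of rigid rational homology spheres.*

We use geometrization and the following results.

**(a)** Closed hyperbolic manifolds, irreducible non-Haken Seifert manifolds (including all spherical ones), and the Hantzsche–Wendt manifold are rigid. This is the generalized Smale conjecture in these cases, due to Hatcher, Gabai, Hong–Kalliongis–McCullough–Rubinstein, McCullough–Soma, Bamler–Kleiner and others. See [5, Section 4] for the combined statement.

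**(b)** For a closed Haken manifold which is not a torus bundle, the subgroup preserving the JSJ tori includes into $\mathrm{Diff}$ by a weak equivalence [11], [13, Section 4], [5, Section 5].

**(c)** A Haken Seifert manifold has a fibration whose group of fibre preserving diffeomorphisms includes into $\mathrm{Diff}$ by a weak equivalence, with six exceptions [15, Section 3.9]. These are $S^1\times D^2$, $T^2\times I$, $T^3$, the orientable $I$-bundle over the Klein bottle, its double, and the Hantzsche–Wendt manifold.

If $Y$ is rigid we take the product cobordism. So assume that it is not. By (a), $Y$ is Haken, and it is either Seifert or has JSJ tori.

By (b) the JSJ tori may be chosen as a subbundle of $E$. The only exception in (c) which can occur as a piece is the $I$-bundle over the Klein bottle. We regard it as a circle bundle over the Möbius band. Its fibre slope is the rationally null-homologous one, and so is canonical. On the other Seifert pieces, (c) gives Seifert fibrations varying continuously over $B$.

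Add to the JSJ tori the boundaries of small saturated neighbourhoods of the singular fibres. Then replace each torus by two parallel copies. We obtain a bundle of tori $\mathcal T\subset E$. It cuts $Y$ into *collars* $T^2\times I$ and *main pieces*, and each torus lies between a collar and a main piece. Each main piece has nonempty boundary, and is of one of three types: hyperbolic, a neighbourhood of a singular fibre, or a circle bundle.

All tori in $Y$ separate, and each side is a rational homology solid torus. In particular, the base of a circle bundle piece has no nonseparating two-sided curve. It is therefore a punctured $S^2$ or a punctured $\mathbb{RP}^2$.

Let $\mathcal M$ be the group of diffeomorphisms of $Y$ preserving the orientation, the class of $\mathfrak s$, the tori, the types of the pieces, and the fibre slopes. The monodromy of $(E,\mathcal T)$ lies in $\mathcal M$.

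The stabilizer in $\mathcal M$ of a torus $T$ preserves its sides, and hence its orientation. It also preserves the two slopes which are rationally null-homologous on the two sides. These slopes are distinct because $b_1(Y)=0$. Therefore *the stabilizer acts on $H_1(T)$ by $\pm1$*. So any slope on $T$ determines an invariant system of slopes on the orbit of $T$.

Let $\mathfrak t_0$ be the translation invariant spin structure of $T$. It is the only one which does not bound, so it is preserved by all diffeomorphisms. Write $\mathfrak s|_T=\mathfrak t_0\otimes\ell$. The flat connection on $\det\mathfrak s$ induces a flat connection on the line bundle $\ell$. Let
$$\theta_T:H_1(T)\to S^1$$
be its holonomy. The connection on $Y$ is unique up to gauge, so $\theta_T$ is invariant under the stabilizer.

**Lemma 6.2.** *If some $f\in\mathcal M$ preserves $T$ and acts on $H_1(T)$ by $-1$, then $\theta_T$ has order exactly two.*

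*Proof.* Invariance gives $\theta_T^2=1$. Suppose that $\theta_T=1$.

Lift $f$ to an automorphism of $\mathfrak s$ preserving the connection. Let $Z_1$ be the mapping torus of $f$ on one side $Y_1$ of $T$. It has a spin$^c$ structure with flat determinant. We have $H_2(Y_1;\mathbb Q)=0$, and $f$ acts by $-1$ on $H_1(Y_1;\mathbb Q)=\mathbb Q$. The Wang sequence gives $H_2(Z_1;\mathbb Q)=0$. The boundary of $Z_1$ is the torus bundle with monodromy $-1$.

Let $Z_2$ be the minimal resolution of the quotient of $T^2\times D^2$ by $(z,w)\mapsto(-z,-w)$. It has the same boundary. Its rational second homology is spanned by the torus fibre, which is null for the intersection form, and four disjoint $(-2)$-spheres. So its signature is $-4$. The form $dz\wedge dw$ trivializes its canonical bundle, and gives a spin structure restricting to $\mathfrak t_0$ on the fibre.

On the common boundary, the two spin$^c$ structures differ by a flat line bundle whose holonomy on the fibre is $\theta_T=1$. This bundle is pulled back from the circle, and hence is topologically trivial. So we may glue $Z_1$ to $Z_2$, suitably oriented, and obtain a closed spin$^c$ 4-manifold.

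Its signature is $\sigma=\pm4$, by additivity. Its class $c_1$ vanishes rationally on both pieces, so $c_1^2=0$. Then the Dirac index $(c_1^2-\sigma)/8$ is not an integer, a contradiction. $\square$

**Lemma 6.3.** *For each $T$ there is a nonzero homomorphism $w_T:H_1(T)\to\mathbb Z/2$ with the following property. Let $\mu$ be primitive with $w_T(\mu)=1$. Then the part of $\mathcal T$ formed by the orbit of $T$ bounds a bundle of solid tori with meridian $\mu$, over which the spin$^c$ (or spin) structure extends.*

*Proof.* This part of $\mathcal T$ is a torus bundle over a finite cover of $B$. By [8] its structure group reduces to $T^2\rtimes\{\pm1\}$. That group acts on the solid torus $U$ with meridian $\mu$, which gives the bundle of solid tori.

A spin structure of $U$ restricts on $T$ to $\mathfrak t_0$ twisted by a flat bundle with holonomy $-1$ along $\mu$. Hence, if $\theta_T(\mu)=-1$, the structure on $T$ extends over $U$ together with its flat connection.

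In the spin case $\theta_T^2=1$, and $\theta_T\ne1$ because $T$ bounds in $Y$. Let $w_T$ be $\theta_T$, written additively. The space of spin extensions over $U$ is then nonempty. It is contractible because $H^i(U,T;\mathbb Z/2)=0$ for $i\le1$. This settles the spin case.

In the spin$^c$ case the space of extensions is nonempty, since $c_1$ vanishes on $T$. Its components are contractible, since $H^i(U,T;\mathbb Z)=0$ for $i\le1$, and they form a torsor over $H^2(U,T;\mathbb Z)=\mathbb Z$. It suffices to find a component fixed by the monodromy.

To an extension assign the class $\kappa\in H^2(U,T;\mathbb R)$ of the Chern form of a determinant connection extending the flat one. This class distinguishes the components. It is locally constant in $b$, because the holonomy on $T$ is. So $\kappa$ is equivariant for the monodromy.

If the stabilizer acts trivially on $H_1(T)$, it follows that every component is fixed, and any nonzero $w_T$ will do. Otherwise $\theta_T$ has order two by Lemma 6.2, and we let $w_T$ be $\theta_T$. Then there is a flat extension. It has $\kappa=0$, so its component is fixed. $\square$

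*Proof of Proposition 6.1.* Let $T$ lie in the boundary of the main piece $M$. If $M$ is of circle bundle type, let $\lambda_T$ be the class of the fibre. Otherwise let $\lambda_T$ be a primitive class which is rationally null-homologous on the side of $T$ not containing $M$.

Choose $\nu_T$ with $\nu_T\cdot\lambda_T=1$ on $\partial M$ and $w_T(\nu_T)=1$. This is possible: if $w_T(\nu_T)=0$, then $w_T(\lambda_T)=1$, and we add $\lambda_T$ to $\nu_T$. Put
$$\mu_T=\nu_T+2n\lambda_T .$$
Here $n=n_1$ for circle bundle pieces and $n=n_2$ for the others, with $1\ll n_1\ll n_2$. We make this choice on one torus in each orbit and transport it by $\mathcal M$.

Lemma 6.3 gives a bundle $\mathcal U$ of solid tori with boundary $\mathcal T$. Attach $\mathcal U\times[-1,1]$ to $E\times[0,1]$ along a thin neighbourhood $\mathcal T\times[-1,1]\subset E\times1$, and round the corners. This is a cobordism from $E$ to the bundle of all the pieces, each filled along the slopes $\mu_T$. It remains to identify the filled pieces.

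*Case 1: a circle bundle piece with $t\ge1$ boundary tori.* Each $\mu_T$ meets the fibre once. So the filled manifold is a circle bundle over $S^2$ or $\mathbb{RP}^2$. By our sign convention its Euler number is $e_0\pm2n_1t$, with $e_0$ independent of $n_1$. This is nonzero for large $n_1$, and then the manifold is spherical.

*Case 2: a hyperbolic piece or a solid torus $M$.* By Mayer–Vietoris, $H_1(Y;\mathbb Q)$ is the quotient of $H_1(M;\mathbb Q)$ by the $\lambda_T$. Thus the $\lambda_T$ span $H_1(M;\mathbb Q)$. So do the nearby classes $\mu_T/2n_2$ for large $n_2$, and the filled manifold is a rational homology sphere. It is either hyperbolic, by Thurston's Dehn filling theorem [27], or a lens space, possibly $S^3$.

*Case 3: a collar.* The filled manifold is a lens space provided that the two slopes differ. If both adjacent pieces are circle bundles, the collar surrounds a JSJ torus, and the two slopes $\lambda_T$ differ by minimality of the JSJ decomposition. If neither is, they differ because $b_1(Y)=0$. In both situations the slopes $\mu_T$ converge projectively to the $\lambda_T$, so they differ for large $n$. If exactly one adjacent piece is a circle bundle, the slopes differ once $n_2$ is large compared with $n_1$.

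In every case the filled piece is a rational homology sphere, and it is rigid by (a). $\square$

*Proof of Theorem 4.2.* If $Y$ is irreducible, apply Proposition 6.1. Otherwise apply Proposition 5.1 first. The resulting bundle is a finite union of families with irreducible fibres over finite covers of $B$. Apply Proposition 6.1 to each of them, regard the cobordisms as bundles over $B$, and glue them to the first cobordism. The fibres of the result are connected. $\square$

This completes the proofs of Theorems 4.1 and 3.1.
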